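\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\e}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ca}{\mathrm{Ca}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\begin{document}

\title[Tips of Steady Drops and Bubbles]{Smoothness and Curvature of the Tips of Steady Drops and Bubbles in Stokes Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a steady drop or bubble with surface tension in a three-dimensional Stokes flow cannot have a conical tip. The interface is only assumed to be Lipschitz, the viscosity ratio is arbitrary, and neither symmetry nor boundedness of the velocity is required. For axisymmetric bubbles we also exclude cusps. When such a bubble is convex and the local capillary number $\Ca$ is large, we show that the relative radius of its tip is $\exp(-(4+o(1))\Ca^2)$. This justifies an exponential law that had been predicted by formal asymptotics.
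\end{abstract}

\maketitle

\addtocounter{section}{-1}
\section{Introduction}

Let $\Gamma$ be a surface in an open set $Q\subset\RR^3$, with unit normal $\nu$ and mean curvature $H$, which separates an ambient fluid of viscosity $\mu_->0$ from a drop of viscosity $\mu_+\ge0$. If $\mu_+=0$ we call the drop a {\it bubble}, and the velocity is then defined only outside it. The equations of steady creeping flow with surface tension $\sigma>0$ are
\begin{equation}\label{strong}
\begin{aligned}
&\dv T=0,\qquad \dv u=0&&\hbox{off }\Gamma,\\
&u\cdot\nu=0,\qquad [T]\nu=\sigma H\nu&&\hbox{on }\Gamma.
\end{aligned}
\end{equation}
Here $T=2\mu\,e(u)-pI$, $e(u)$ is the symmetric part of $\nabla u$, and $[T]$ is the jump of $T$. For a Lipschitz surface $\Gamma$, a {\it weak solution} consists of $u\in H^1$ and $p\in L^2$ such that $\dv u=0$, $u\cdot\nu=0$, and
\begin{equation}\label{weak}
\int_QT:\nabla v\,dx+\sigma\int_\Gamma\dv_\Gamma v\,dA=0
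\end{equation}
for all Lipschitz vector fields $v$ with compact support in $Q$.

Taylor \cite{T1} observed in 1934 that drops of small viscosity develop pointed ends in a strong flow. The slender-body theory of \cite{T2}, \cite{B}, \cite{AL} gives conical ends, but it is not valid very close to them, and Buckmaster \cite{B} suggested that the tip of a bubble is really a cusp. The computations in \cite{EC} indicate a rounded tip instead. Courrech du Pont and Eggers \cite{CE}, \cite{E} predicted by formal asymptotics that its curvature is exponential in the square of the strength of the flow. We want to decide whether \eqref{strong} admits conical or cusped tips and, if the tip is rounded, to find its size. Let us describe the results in two settings.

\medskip\noindent
{\bf I.} Let $\Gamma$ be a Lipschitz graph through the origin, and let $\mu_+\ge0$ be arbitrary. A {\it blow-up} is a limit of $r_j^{-1}\Gamma$ with $r_j\to0$. We call a cone {\it pointed} if it is not a union of parallel lines, i.e.\ if it is neither a plane nor a wedge. Theorem \ref{th1} in Section 3 shows: {\it the interface of a weak solution never has a pointed tangent cone; if $u$ is bounded and just one blow-up is a cone, then $\Gamma$ is $C^\infty$ near the origin.} In particular, convex and piecewise smooth drops with bounded velocity are smooth. For any weak solution, the singular set of $\Gamma$ has dimension at most one.

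\medskip\noindent
{\bf II.} Let the flow be axisymmetric, with a bubble occupying $\{z>0,\ \rho<a(z)\}$ in cylindrical coordinates, where $a$ is nondecreasing. Take $\mu_-=\sigma=1$, let $\theta(r)=a(r)/r$, and let $U(r)$ be the speed on the axis at distance $r$ beyond the tip. We shall find that, while $\theta$ is small, these quantities approximately obey
\begin{equation}\label{system}
\frac{dU}{dt}=-\frac\theta4,\qquad 2U\theta=1,\qquad\hbox{where } t=-\log r.
\end{equation}
Thus $U^2$ decreases at the rate $1/4$, and the bubble ceases to be slender at a finite value of $t$. Theorems \ref{th2} and \ref{th3} in Section 4 state: {\it the tip is never a cusp; if the bubble is convex and the flow at scale $R$ is nearly uniform with large speed $\Ca$, then the radius $1/\kappa$ of the tip satisfies}
\[
\log(\kappa R)=(4+o(1))\,\Ca^2,
\]
{\it and $\theta(r)=(1+o(1))(\log\kappa r)^{-1/2}$ at intermediate scales.}

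\medskip
The last result is an a priori statement about all solutions with these properties; we do not construct them. We also leave open the regularity of Lipschitz interfaces at points not covered by Theorem \ref{th1}, and the possibility of cusps when $\mu_+>0$.

We now describe the methods. Since $u$ is tangent to $\Gamma$, surface tension does no work, and this leads to an $\e$-regularity theorem by the blow-up method of De Giorgi. On a cone we use the test field
\[
\frac{u}{|x|}+\frac{x}{|x|^3}\int_0^1x\cdot u(tx)\,dt,
\]
which is solenoidal and tangent to the cone, to prove that $|e(u)|^2/|x|$ is integrable. This is a weighted positivity property in the sense of Maz'ya \cite{M}. The device of changing only the radial component of the velocity comes from the spectral theory of the Stokes system in cones; cf.\ \cite{KMS} and \cite[Chapters 5 and 6]{KMR}. In setting {\bf II} we split off the uniform part of the flow, show that the remainder stays bounded, and obtain \eqref{system} by testing \eqref{weak} with a Stokeslet and with a line source. For linear equations, a reduction of pointwise regularity to a dynamical system in $-\log r$ for the lowest modes is carried out in \cite{MM}.

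Let us compare these results with earlier work. The relation $2U\theta=1$ belongs to Taylor's formal theory, and the logarithmic drift of the slope was derived formally in \cite{CE}, \cite{E}. In two dimensions there are exact solutions \cite{R}, \cite{JM}, and those of \cite{JM} have exponentially large curvature. Bemelmans and Friedman \cite{BF} proved that a viscous free surface is analytic if it is sufficiently smooth to begin with, a hypothesis which excludes tips. We know of no earlier regularity theorem for \eqref{strong} in three dimensions that starts from a Lipschitz interface, and of no earlier proof of the exponential law.

\section{A Model Problem for a Flat Interface}

We write $\|\cdot\|_G$ for the norm in $L^2(G)$ and $f_G$ for the mean value of $f$. The following facts will be used throughout; cf.\ \cite{ADM}, \cite{Bo}. If $G\subset\RR^3$ is a John domain of diameter one, then every $g\in L^2(G)$ with $g_G=0$ is the divergence of a field in $H^1_0(G)$ of norm at most $C\|g\|_G$, and
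\begin{equation}\label{john}
\begin{gathered}
\|v-v_G\|_{L^6(G)}\le C\|\nabla v\|_G,\qquad
\|\nabla v-(\nabla v)_G\|_G\le C\|e(v)\|_G,\\
\|q-q_G\|_G\le C\|\nabla q\|_{H^{-1}(G)}.
\end{gathered}
\end{equation}
Here $C$ depends only on the John constant. Bi-Lipschitz images of John domains are John domains.

Let us linearize \eqref{weak}, with $\sigma=1$, about the plane $\Pi=\{x_3=0\}$ and a constant tangential velocity $c$. For $Z=(w,\pi,k)$ define $\mathcal LZ=(F,g,\beta)$ by
\begin{gather*}
F[v]=\int(2\mu\,e(w)-\pi I):\nabla v\,dx+\int_\Pi\nabla k\cdot\nabla v_3\,dx',\\
g=\dv w,\qquad \beta=w_3|_\Pi-c\cdot\nabla k.
\end{gather*}
If $\mu_+=0$, only the lower half-space is used; otherwise $w$ has no jump across $\Pi$. Let $X^m=H^{m+1}\times H^m\times H^{m+3/2}(\Pi)$, the first two norms being taken in each half-space. Let $Y^m$ consist of the triples with $g\in H^m$, $\beta\in H^{m+1/2}(\Pi)$ and $F\in(H^1)^*$, where for $m\ge1$ we require that $F$ be given by a volume density in $H^{m-1}$ and a surface density in $H^{m-1/2}(\Pi)$. Tangential derivatives map $Y^{m+1}$ to $Y^m$, and the commutator of $\mathcal L$ with a cutoff function maps $X^m$ to $Y^{m+1}$.

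\begin{proposition}\label{model}
If $Z\in X^0$ is supported in the unit ball and $\mathcal LZ\in Y^m$, then $Z\in X^m$ and $\|Z\|_{X^m}\le C_m\|\mathcal LZ\|_{Y^m}$.
\end{proposition}

\noindent{\bf Proof.} By \eqref{john} on each side, $\|\pi\|\le C(\|\nabla w\|+\|F\|)$. Extending $v_3$ from $\Pi$, we get the same bound for $\|\Delta k\|_{H^{-1/2}}$, and hence for $\|k\|_{H^{3/2}}$. Now take $v=w$. Since $c\cdot\nabla$ is skew-symmetric,
\[
\int2\mu|e(w)|^2=F[w]+\int\pi g+\langle\Delta k,\beta\rangle .
\]
Korn's inequality gives the case $m=0$. Applying it to difference quotients, we bound the tangential derivatives of $Z$ of order at most $m$ in $X^0$. The remaining derivatives are found successively from the equations in each half-space, which can be solved for $\partial_3w_3$, $\partial_3\pi$, $\partial_3^2w_1$ and $\partial_3^2w_2$. \hfill$\Box$

\begin{corollary}\label{smooth}
If $w,k\in H^1$, $\pi\in L^2$ and $\mathcal LZ=0$ in a ball about the origin, then $Z$ is smooth up to $\Pi$ in every smaller ball, with bounds that are uniform for bounded $c$.
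\end{corollary}

Indeed, $\Delta k$ is locally in $H^{-1/2}$, so $Z$ is locally in $X^0$, and we apply the proposition repeatedly with cutoff functions.

\section{Lipschitz Interfaces}

Let $\Gamma=\{x_3=h(x')\}$, where $h(0)=0$ and $|\nabla h|\le L$, with the drop lying above $\Gamma$. Let $B_r$ be the disc $|x'|<r$, let $Q_r=B_r\times\{|x_3|<(L+1)r\}$, and let $Q_r^\pm$ be its parts above and below $\Gamma$. Put $\Om_r=Q_r$ if $\mu_+>0$ and $\Om_r=Q_r^-$ otherwise. After scaling, these sets are uniformly bi-Lipschitz to cylinders. Constants in Sections 2 and 3 may depend on $L$ and $\mu_\pm$.

The rescaling $u(rx)$, $rp(rx)$, $h(rx')/r$ preserves \eqref{weak}. So does adding a constant to $p$, or dividing $u,p,\sigma$ by a positive constant. We take $\sigma=1$ unless otherwise stated, and allow $\sigma=0$ as a limiting case. Let $\bar u_r$ be the mean of $u$ on $\Om_r$, let $\ell_r$ be the best affine approximation of $h$ in $L^2(B_r)$, and define
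\[
m(r)=|\Om_r|^{-1/2}\|u\|_{\Om_r},\qquad
E(r)=r^{-3/2}\|u-\bar u_r\|_{\Om_r}+r^{-2}\|h-\ell_r\|_{B_r}.
\]
For $q\in\RR^2$ put $J=(1+|q|^2)^{1/2}$, $b=q/J$ and $N=(-q,1)$. With $q=\nabla h$, $V(x')=v(x',h(x'))$, and summation over $j=1,2$, we have
\begin{equation}\label{variation}
\int_\Gamma\dv_\Gamma v\,dA=\int\big(J\dv V'+b_j\,N\cdot\partial_jV\big)\,dx'=:\int S(\nabla h):\nabla V\,dx'.
\end{equation}
The following lemma is evident for smooth $\Gamma$; we prove it in Appendix A.

\begin{lemma}\label{tangent}
For a weak solution with $\sigma\ge0$, we have $\int T:\nabla v=0$ for every compactly supported $v\in H^1$ with $v\cdot\nu=0$ on $\Gamma$.
\end{lemma}

Consider a weak solution in $Q_1$ with $\sigma\ge0$. Let $1/2\le t\le1$, let $\psi$ be Lipschitz with support in $B_t$, and let $0<\delta\le1/2$. Taking $v=\psi(x')\chi((x_3-h)/\delta^2)e_3$ in \eqref{weak}, where $\chi$ is a cutoff function, we obtain
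\begin{equation}\label{curv}
\sigma\Big|\int b(\nabla h)\cdot\nabla\psi\Big|\le C\|T\|_{Q_t}\big(\delta\|\nabla\psi\|+\delta^{-1}\|\psi\|\big).
\end{equation}
Let $p_t^\pm$ be the means of $p$ on $Q_t^\pm$. By \eqref{john}, $\|p-p^\pm_t\|_{Q_t^\pm}\le C\|e(u)\|_{\Om_t}$. The same test field, with $\psi$ and $\delta$ fixed and $\int\psi=1$, estimates $p_t^+-p_t^-$. Hence, for any affine $\ell$,
\begin{equation}\label{pressure}
\|T+p_t^+I\|_{Q_t}\le C\big(\|e(u)\|_{\Om_t}+\sigma\|\nabla(h-\ell)\|_{B_t}\big).
\end{equation}

\begin{lemma}\label{cacc}
{\rm(i)} For all $\sigma\ge0$ we have $\|\nabla u\|_{\Om_{1/2}}\le C\,m(1)$, with $C$ independent of $\sigma$.

{\rm(ii)} If $\sigma=1$ and $|\bar u_1|\le M$, then $\|\nabla u\|_{\Om_{1/2}}+\|\nabla(h-\ell_1)\|_{B_{1/2}}\le C_M\,E(1)$.
\end{lemma}

\noindent{\bf Proof.} Let $1/2\le s<t\le1$, $d=t-s$ and $t'=(s+t)/2$. Recall that if a bounded function satisfies $X(s)\le\frac12X(t)+Ad^{-n}$ for all such $s,t$, then $X(1/2)\le C_nA$; cf.\ \cite[Lemma 6.1]{G}. Choose a cutoff function $\eta=\eta_1(x')\eta_2(x_3)$ supported in $Q_t$ and equal to $1$ on $Q_s$, with $|\nabla\eta|\le C/d$, such that $\eta_1$ is supported in $B_{t'}$ and $\eta_2=1$ on $Q_{t'}$.

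For (i), apply Lemma \ref{tangent} to $\eta u$. The integral of $u\cdot\nabla\eta$ over either side vanishes, so $p$ may be replaced by $p-p_t^\pm$. Thus $\|e(u)\|^2_{\Om_s}\le Cd^{-1}\|e(u)\|_{\Om_t}m(1)$, and (i) follows by iteration and Korn's inequality.

For (ii), put $c=\bar u_1$, $k=h-\ell_1$, $E=E(1)$ and $X(t)=\|\nabla u\|_{\Om_t}+\|\nabla k\|_{B_t}$. Normalize $p_t^+=0$, so that $\|T\|_{Q_t}\le CX(t)$. We have $|\nabla\ell_1|\le C$, and $b$ is strongly monotone on bounded sets. So \eqref{curv} with $\psi=\zeta^2k$, where $\zeta$ is a cutoff function between $B_{t'}$ and $B_t$, gives
\begin{equation}\label{c1}
\|\nabla k\|_{B_{t'}}\le C\delta X(t)+C\delta^{-2}d^{-1}E.
\end{equation}
Next, Lemma \ref{tangent} and \eqref{variation} give
\[
\int T:\nabla\big(\eta(u-c)\big)\,dx=\int\big(J\,c'\cdot\nabla\eta_1+(c\cdot N)\,b\cdot\nabla\eta_1\big)\,dx'.
\]
Let the subscript $0$ denote values at $q=\nabla\ell_1$. If we replace $J$ by $J_0+b_0\cdot\nabla k$ and $b$ by $b_0$, then the right side vanishes after integration by parts, because $c\cdot N=c\cdot N_0-c'\cdot\nabla k$. The replacement changes the integrand by at most $Cd^{-1}(M|\nabla k|+|c\cdot N|)|\nabla k|$. Since $c\cdot N=(c-u)\cdot N$ on $\Gamma$, the trace inequality yields
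\[
\|e(u)\|_{\Om_s}^2\le Cd^{-1}X(t)E+C_Md^{-1}\|\nabla k\|_{B_{t'}}(X(t)+E).
\]
Use \eqref{c1} with $\delta$ a small multiple of $d$, and Korn's inequality. We get $X(s)\le\frac12X(t)+C_Md^{-4}E$, which proves (ii). \hfill$\Box$

\begin{lemma}\label{compact}
Let $(u_j,p_j,h_j)$ be weak solutions in $Q_1$ with $m_j(1)\le M$ and $\sigma_j\to\sigma\in[0,\infty)$. After normalizing the pressures, a subsequence converges in $Q_{1/2}$ to a weak solution with surface tension $\sigma$. The quantities $\bar u_r$, $m(r)$ and $E(r)$ converge for each $r\le1/2$.
\end{lemma}

\noindent{\bf Proof.} If $\mu_+=0$, extend $u_j$ across $\Gamma_j$ by reflection. By Lemma \ref{cacc}(i) and \eqref{pressure}, we may assume that $h_j\to h$ uniformly, $u_j\rightharpoonup u$ in $H^1$, and $T_j\rightharpoonup T$ in $L^2$. The condition $u\cdot\nu=0$ is preserved, since it amounts to $\dv(1_{Q^-}u)=0$. If $\sigma=0$, the surface term tends to zero. If $\sigma>0$, apply \eqref{curv} to $h_j$ with $\psi=\zeta^2(h_j-h)$, and let $j\to\infty$ and then $\delta\to0$. The monotonicity of $b$ gives $\nabla h_j\to\nabla h$ locally in $L^2$, so we may pass to the limit in \eqref{variation}. \hfill$\Box$

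\begin{proposition}\label{eps}
For every $M$ there are $\e_M>0$ and $C_M$ with the following property. If $|\bar u_r|\le M$ and $E(r)\le\e_M$, then $h$ is smooth in $B_{r/4}$, with $|\nabla^2h|\le C_M/r$, and $u,p$ are smooth up to $\Gamma$ from each side in $Q_{r/4}$.
\end{proposition}

\noindent{\bf Proof.} Take $r=1$. We claim that there are $\tau,\e>0$ such that
\begin{equation}\label{decay}
|\bar u_1|\le M+1,\quad E(1)\le\e\quad\Longrightarrow\quad E(\tau)\le\tau^{7/8}E(1).
\end{equation}
Consider solutions with $E_j=E_j(1)\to0$, means $c_j\to c$ where $|c_j|\le M+1$, and affine approximations $\ell_j\to\ell$. By Lemma \ref{cacc}(ii) and \eqref{pressure}, a subsequence of
\[
w_j=(u_j-c_j)/E_j,\qquad\pi_j=p_j/E_j,\qquad k_j=(h_j-\ell_j)/E_j
\]
converges weakly in $H^1\times L^2\times H^1$ on $Q_{1/2}$ to some $(w,\pi,k)$. Moreover $\nabla h_j\to\nabla\ell$ boundedly and in measure. Subtracting the constant $S(\nabla\ell_j)$ in \eqref{variation}, we see that for smooth $v$ the surface term divided by $E_j$ tends to
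\[
\int(S'(\nabla\ell)\nabla k):\nabla V\,dx'=\int(b'(\nabla\ell)\nabla k)\cdot\nabla(V\cdot N_0)\,dx'.
\]
(The equality is the linearization of \eqref{noether} below.) This is $\int_\Pi\nabla(k/J_0)\cdot\nabla(v\cdot\nu)\,dA$, where $\Pi$ is now the graph of $\ell$ and $\nu$ is its upward normal.

On $\Gamma_j$ we have $w_j\cdot N(\nabla h_j)=c_j'\cdot\nabla k_j-\gamma_j$ with constants $\gamma_j$, which must be bounded. The traces of $w_j$ converge in $L^2$, so this relation passes to the limit. After a rotation and the addition of a constant to $w$, we therefore have $\mathcal L(w,\pi,k/J_0)=0$. Corollary \ref{smooth} gives $\limsup E_j(\tau)/E_j\le C_M\tau$ for small $\tau$. Choosing $\tau$ with $C_M\tau<\tau^{7/8}$, we obtain \eqref{decay} by contradiction.

Since $|\bar u_\tau-\bar u_1|\le C_\tau E(1)$, we can iterate \eqref{decay} if $\e_M$ is small, and we can do so about every point of $\Gamma$ over $B_{1/2}$. Thus $E(s)\le Cs^{7/8}$ at all these points. It follows that $h\in C^{1,7/8}$ and, by interior estimates for the Stokes system, that
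\begin{equation}\label{holder}
|\nabla u|+|p|\le C\operatorname{dist}(x,\Gamma)^{-1/8}\quad\hbox{in }Q_{1/3}.
\end{equation}
The higher derivatives are estimated in Appendix B. \hfill$\Box$

\section{Conical Points}

Suppose first that $h$ is homogeneous of degree one. Let $K^\pm$ be the cones above and below $\Gamma$, and let $K$ be $\RR^3$ or $K^-$ according as $\mu_+>0$ or $\mu_+=0$. Let $\mathcal H$ be the space of solenoidal fields $v\in L^6(K)$ with $\nabla v\in L^2(K)$ and $v\cdot\nu=0$ on $\Gamma$. By Korn's inequality it is a Hilbert space with inner product $\int2\mu\,e(v):e(w)$. Let $\mathcal H_\e$ be the subspace of fields that vanish for $|x|<\e$. With $r=|x|$, define
\[
\varphi(x)=\int_0^1x\cdot v(tx)\,dt,\qquad Wv=\frac vr+\frac{\varphi\,x}{r^3}.
\]
Since $x\cdot\nabla\varphi=x\cdot v$, the field $Wv$ is solenoidal, and it is tangent to $\Gamma$ because $x\cdot\nu=0$. The inequalities of Minkowski and Hardy give
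\[
\|r^{-2}\varphi\|_K+\|r^{-1}\nabla\varphi\|_K\le C\big(\|v/r\|_K+\|\nabla v\|_K\big)\int_0^1t^{-1/2}dt\le C\|\nabla v\|_K.
\]
Consequently $W$ maps $\mathcal H_\e$ to itself, and
\begin{equation}\label{Wbound}
\|Wv\|_K+\|r\nabla Wv\|_K\le C\|\nabla v\|_K .
\end{equation}

\begin{lemma}\label{positive}
For $v\in\mathcal H_\e$,
\[
\int_K\mu\,e(v):e(Wv)\,dx=\int_K\mu\Big(\frac{|e(v)|^2}{r}+\frac{|\nabla\varphi-v|^2}{2r^3}\Big)dx .
\]
\end{lemma}

\noindent{\bf Proof.} Let a dot denote $x\cdot\nabla$. Both sides are continuous on $\mathcal H_{\e/2}$. So, averaging $v(tx)$ over $t$ near $1$ with a smooth weight, we may assume that $\dot v\in\mathcal H_{\e/2}$. Put $\xi=\nabla\varphi-v$. Since $e(v)$ has trace zero,
\[
e(v):e(Wv)=r^{-1}|e(v)|^2+r^{-3}\,(e(v)x)\cdot\xi-3r^{-5}\varphi\;x\cdot\dot v .
\]
Also $2e(v)x=\dot v+\nabla\dot\varphi-v=2\dot v+\dot\xi+\xi$. Therefore
\[
e(v):e(Wv)=\frac{|e(v)|^2}{r}+\frac{|\xi|^2}{2r^3}
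+\frac1{r^3}\,x\cdot\nabla\Big(\frac{|\xi|^2}4-\frac{|v|^2}2\Big)+\dot v\cdot\nabla\Big(\frac\varphi{r^3}\Big).
\]
The third term integrates to zero along almost every ray. The fourth integrates to zero over each side of $\Gamma$, since $\dot v$ is solenoidal and tangent to $\Gamma$. There is no contribution from infinity, since $r^{-3}(|\xi|^2+|v|^2)$ and $r^{-4}|\varphi||\dot v|$ are integrable. \hfill$\Box$

\begin{proposition}\label{cone}
If $\Gamma$ is a cone, then every weak solution near the origin with $\sigma\ge0$ satisfies
\begin{equation}\label{small}
\|\nabla u\|^2_{\Om_r}+\|T\|^2_{Q_r}=o(r)\quad\hbox{as }r\to0.
\end{equation}
\end{proposition}

\noindent{\bf Proof.} For small $s$, multiply $u$ by a cutoff function and correct the divergence in $K^\pm\cap\{s<|x|<2s\}$; the compatibility conditions hold because $u\cdot\nu=0$. We obtain $u^s\in\mathcal H$ which equals $u$ for $|x|<s$, and $u^s\to0$ in $\mathcal H$ as $s\to0$. Fix $s$, and let $v_\e$ be the orthogonal projection of $u^s$ on $\mathcal H_\e$. Since $u^s-u^\e\in\mathcal H_\e$, we have $v_\e\to u^s$ as $\e\to0$.

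Let $\zeta$ be a cutoff function supported in $|x|<s$ and equal to $1$ near the origin. If $\mu_+=0$, take $p=0$ in the bubble. For $w\in\mathcal H$, Lemma \ref{tangent} applied to $\zeta w$ gives
\[
\int_K2\mu\,e(u^s):e(w)=\int_K2\mu(1-\zeta)\,e(u^s):e(w)-\int_KTw\cdot\nabla\zeta .
\]
Take $w=Wv_\e\in\mathcal H_\e$. The right side is bounded as $\e\to0$ by \eqref{Wbound}, and on the left we may replace $u^s$ by $v_\e$. By Lemma \ref{positive} and Fatou's lemma, $|e(u)|^2/|x|$ is integrable near the origin. Hence $\|e(u)\|_{\Om_r}^2=o(r)$.

Finally, let $A_r$ be the mean of $\nabla u$ on $\Om_r$, or of $p$ on $Q_r^\pm$. By \eqref{john}, $A_r-A_{2r}=o(1/r)$, so $A_r=o(1/r)$. Another application of \eqref{john} gives \eqref{small}. \hfill$\Box$

\medskip
We now return to a general Lipschitz graph.

\begin{theorem}\label{th1}
Let $(u,p,h)$ be a weak solution near the origin, with $\sigma>0$, $\mu_->0$ and $\mu_+\ge0$.

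{\rm(a)} If $r_j^{-1}\Gamma$ converges to a cone and $m(r_j)$ is bounded for some sequence $r_j\to0$, then $\Gamma$ is $C^\infty$ near the origin, and $u,p$ are smooth up to $\Gamma$.

{\rm(b)} The blow-ups of $\Gamma$ cannot all be pointed cones.

{\rm(c)} If the solution is symmetric about the $x_3$-axis and all blow-ups are cones, then the conclusion of {\rm(a)} holds.
\end{theorem}

\noindent{\bf Proof.} (a) By Lemma \ref{compact}, a subsequence of the rescaled solutions converges to a solution whose interface is a cone. For this limit, combine \eqref{small} with \eqref{curv} at scale $r$ and let $r\to0$. By homogeneity we find $\dv b(\nabla h)=0$. Lipschitz solutions of the minimal surface equation are smooth, so the cone is a plane. The limit then solves the model problem with $k=0$, and is smooth on each side by Corollary \ref{smooth}. Hence there are $M$ and $\tau$ for which it satisfies $|\bar u_\tau|<M$ and $E(\tau)<\e_M$. The original solution satisfies these inequalities at scale $\tau r_j$ for large $j$, and Proposition \ref{eps} applies.

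(b) and (c). By (a), it suffices in both cases to exclude the possibility that $m(r)\to\infty$ as $r\to0$. In that event, let $r_j$ minimize $m$ on $(0,1/j]$. Rescale by $r_j$, and divide $u,p,\sigma$ by $m(r_j)$. Lemma \ref{compact} gives a limit solution with $\sigma=0$, whose interface is a cone, and for which $m(r)\ge1$ for all $r\le1/2$.

For this limit, \eqref{small} shows that $u(r\,\cdot)-\bar u_r\to0$ in $H^1(\Om_1)$. So $\liminf|\bar u_r|\ge1$, while $\bar u_r\cdot\nu\to0$ in $L^2(\Gamma\cap Q_1)$ by the trace inequality. Any limit point of $\bar u_r/|\bar u_r|$ is therefore tangent to the cone almost everywhere, and the cone is not pointed. In the symmetric case this vector would be $\pm e_3$, which is not tangent to a Lipschitz graph. In both cases we have a contradiction. \hfill$\Box$

\begin{corollary}
If $u$ is bounded and $\Gamma$ has a tangent cone at every point, for example if the drop is convex, then $\Gamma$ is smooth.
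\end{corollary}

\begin{corollary}
For every weak solution, $\Gamma$ is smooth outside a closed set of Hausdorff dimension at most one. If $u$ is bounded, this set has zero length.
\end{corollary}

\noindent{\bf Proof.} Since $u\in H^1$, we have $\|\nabla u\|^2_{\Om_r}=o(r)$ about all points outside a set of zero length, and $m(r)$ is bounded about all points outside a set of dimension at most one; cf.\ \cite[Sections 2.4, 4.7 and 4.8]{EG}. At a point with both properties, \eqref{small} follows as in the last step of Proposition \ref{cone}. By \eqref{curv}, every blow-up is an entire minimal graph, and hence a plane. Now apply Theorem \ref{th1}(a). \hfill$\Box$

\begin{corollary}\label{uniform}
For every $M$ there are $s,C>0$ such that $|\nabla^2h|\le C$ in $B_s$ for all axisymmetric weak solutions in $Q_1$ with $h$ convex and $m(1)\le M$.
\end{corollary}

\noindent{\bf Proof.} Any sequence of such solutions has a subsequence converging to an axisymmetric solution with convex $h$. This limit is smooth near the origin by Theorem \ref{th1}(c). So Proposition \ref{eps} applies at one fixed scale to all but finitely many members of the subsequence. The assertion follows by contradiction. \hfill$\Box$

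\section{Axisymmetric Bubbles}

In this section $\mu_+=0$, $\mu_-=\sigma=1$, and the pressure in the bubble is zero. We write $z=x_3$ and $\rho=|x'|$. The bubble is $\{z>0,\ \rho<a(z)\}$, where $a$ is continuous and nondecreasing on $[0,R]$, $a(0)=0$, and $a$ is smooth and positive for $z>0$. Let $G_r$ be the part of the cylinder
\[
\mathcal C_r=\{\rho<r,\ -2r<z<r\}
\]
outside the closed bubble. We consider axisymmetric solutions of \eqref{strong} in $G_R$ that are smooth up to $\Gamma\setminus\{0\}$ and have $\nabla u,p\in L^2$. They satisfy \eqref{weak}, as one sees by cutting off $v$ near the origin. Define
\[
\theta(r)=\frac{a(r)}r,\qquad U(r)=-u_z(0,0,-r),\qquad
D(r)^2=\frac1r\int_{G_r}\big(|\nabla u|^2+p^2\big)dx .
\]
In our units $U(r)$ is a local capillary number, and $D(r)$ measures the departure from uniform flow. We shall use the condition
\begin{equation}\label{slope}
a'\le1\ \hbox{ on }(r/2,r)\quad\hbox{whenever }\theta(r)\le1/4 .
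\end{equation}
It holds if $a$ is concave, and it holds for small $R$ if $a'(z)\to0$ as $z\to0$. The precise form of \eqref{system} is the following proposition, which we prove in Appendix C.

\begin{proposition}\label{dyn}
There are absolute constants $\theta_0\in(0,1/4)$, $\alpha>0$ and $C$ such that \eqref{slope} implies the following.

{\rm(i)} If $\theta(r)\le1/4$, then $|U(r)|\,\theta(r)+r|U'(r)|\le CD(r)$.

{\rm(ii)} If $\theta\le\theta_0$ on $[r_1,r_2]$, then $D(r_1)\le C+C(r_1/r_2)^\alpha D(r_2)$.

{\rm(iii)} Given $M$ and $\e>0$, there is $\theta_1>0$ such that $\theta(2r)\le\theta_1$ and $D(2r)\le M$ imply $|2U(r)\theta(r)-1|\le\e$.

{\rm(iv)} If $\theta\le\theta_0$ and $D\le M$ on $[r_1,r_2]$, then
\[
\Big|U(r_2)-U(r_1)-\frac14\int_{r_1}^{r_2}\theta\,\frac{dr}r\Big|\le C_M+C_M\int_{r_1}^{r_2}\theta^{4/3}\,\frac{dr}r .
\]
\end{proposition}

\begin{theorem}\label{th2}
If $a'(z)$ has a limit in $[0,\infty]$ as $z\to0$, then the bubble is smooth at its tip. In particular, the tip is neither a cone nor a cusp.
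\end{theorem}

\noindent{\bf Proof.} If the limit is not zero, then $\Gamma$ is a Lipschitz graph over the $x'$-plane near the origin and has a tangent cone there, so Theorem \ref{th1}(c) applies. Suppose that the limit is zero. Then $\theta(r)\to0$, and $D$ is bounded by (ii). By (iii), $U(r)\to+\infty$ as $r\to0$. But (iv) gives $U(r_1)\le U(r_2)+C_M$ for all $r_1<r_2$ once $r_2$ is small, which is a contradiction. \hfill$\Box$

\medskip
We measure the sharpness of the tip by
\[
\kappa=\sup_{0<z\le R}\frac{2z}{a(z)^2+z^2}.
\]
Thus $1/\kappa$ is the radius of the largest ball in the bubble that touches the tip.

\begin{theorem}\label{th3}
For every $\e>0$ there is $\delta>0$ with the following property. Suppose that $a$ is concave, that $a(R)\le R/4$, and that $\Ca=|U(R)|$ satisfies $1+D(R)\le\delta\,\Ca$. Then
\[
\big|\log(\kappa R)-4\,\Ca^2\big|\le\e\,\Ca^2,
\]
and
\[
\big|\theta(r)^2\log(\kappa r)-1\big|\le\e\qquad\hbox{for }\ (\delta\kappa)^{-1}\le r\le R\,\Ca^{-1/\alpha}.
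\]
\end{theorem}

\noindent{\bf Proof.} Take $R=1$ and $\e$ small. It suffices to obtain errors $O(\e)$ with absolute constants. Let $M=C(1+2^\alpha)$, with $C$ as in (ii). Choose $\theta_1\le\theta_0$ as in (iii), and so small that $C_M\theta_1^{1/3}\le\e$ in (iv). We take $\delta$ small compared with $\theta_1$ and $\e$.

By concavity $\theta$ is nonincreasing. It tends to infinity at $0$ by Theorem \ref{th2}, and $\theta(1)\le C\delta$ by (i). So there is $r_*\in(0,1)$ with $\theta(r_*)=\theta_1$. Put $r_0=\Ca^{-1/\alpha}$. For $\max(r_*,r_0)\le r\le1$, (i) and (ii) give
\begin{equation}\label{initial}
|U(r)-U(1)|\le C\delta\,\Ca+C\log\Ca\le\e\,\Ca,\qquad\theta(r)\le C\delta<\theta_1 .
\end{equation}
Hence $r_*<r_0$. By (ii), $D\le M$ on $[r_*,2r_0]$, and so $|2U\theta-1|\le\e$ on $[r_*,r_0]$.

On this interval define the increasing function
\[
Y(r)=\int_{r_*}^r\frac{ds}{8sU(s)} .
\]
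Since $0<U(r_*)\le1/\theta_1$, part (iv) gives $U=(1+O(\e))Y+O_\e(1)$. Therefore
\begin{equation}\label{law}
\log\frac r{r_*}=\int_{r_*}^r8U\,dY=4(1+O(\e))\,U(r)^2+O_\e(1).
\end{equation}

It remains to compare $r_*$ with $1/\kappa$. Taking $z=r_*$ in the definition of $\kappa$, we see that $\kappa r_*\ge1$. For the converse, rescale so that $r_*=1$. The part of $\Gamma$ with $z<1$ is the graph of a convex function $h$ whose Lipschitz constant on $B_{\theta_1/2}$ is at most $2/\theta_1$. Also $\|u\|_{G_1}\le C(U(1)+D(1))\le C_\e$. Corollary \ref{uniform}, applied in a smaller cylinder, gives $z\le C_\e a(z)^2$ when $a(z)\le s_\e$. For all other $z$ we have $2z/(a^2+z^2)\le1/s_\e$. Thus $\kappa r_*\le C_\e$, and we may replace $r/r_*$ by $\kappa r$ in \eqref{law}.

The first assertion now follows by taking $r=r_0$ and using \eqref{initial}. The second follows from $2U\theta=1+O(\e)$, since the term $O_\e(1)$ is negligible when $\kappa r\ge1/\delta$. \hfill$\Box$

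\appendix

\section{Tangential test fields}

In this appendix we prove Lemma \ref{tangent}. The case $\sigma=0$ is trivial, so let $\sigma>0$. We first show that $\nabla h$ is locally in $H^{1/2}$.

Vertical test fields in \eqref{weak} show that $f=-\dv b(\nabla h)$ is locally in $H^{-1/2}$. Let $\eta$ be a cutoff function, $\tilde h=\eta h$, $\tilde f=\eta f$, and $\delta_yh=h(\cdot+y)-h$. Test the equation for $\delta_yf$ with $\eta^2\delta_yh$ and use the monotonicity of $b$. For $|y|<y_0$ we obtain
\[
c\,\|\delta_y\nabla\tilde h\|^2\le\langle\delta_y\tilde f,\delta_y\tilde h\rangle+C|y|^{3/2}.
\]
Here the commutators with $\eta$ have been estimated by means of $\|\delta_y\eta\|_{C^1}\le C|y|$ and $\|\delta_yg\|_{H^{1/2}}\le C|y|^{1/2}\|g\|_{H^1}$. Integrate against $|y|^{-3}dy$ over $\e<|y|<y_0$. The resulting Fourier multiplier $\lambda_\e(\xi)=\int|e^{iy\cdot\xi}-1|^2|y|^{-3}dy$ is bounded, and is at most $C\min(|\xi|,|\xi|^2)$. By the Cauchy--Schwarz inequality,
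\[
\int\lambda_\e\,|\xi|^2\,|\mathcal F\tilde h|^2\,d\xi\le C\|\tilde f\|^2_{H^{-1/2}}+C.
\]
Letting $\e\to0$, we get $\tilde h\in H^{3/2}$.

It follows that $S(\nabla h)$ and $b(\nabla h)$ are locally in $H^{1/2}$. So \eqref{weak} extends to compactly supported $v\in H^1$, with \eqref{variation} read as a pairing between $H^{1/2}$ and $H^{-1/2}$. For smooth $h$ and $V$, integration by parts gives
\begin{equation}\label{noether}
\int S(\nabla h):\nabla V=\int b(\nabla h)\cdot\nabla(V\cdot N).
\end{equation}
This remains true for our $h$ and for $V\in H^{1/2}\cap L^\infty$. Indeed, if we mollify both, then $S$ and $b$ converge weakly in $H^{1/2}$. The product $V\cdot N$ converges strongly, since its factors are uniformly bounded and converge strongly.

The lemma follows for bounded $v$, because $V\cdot N=0$. A general $v$ is the limit in $H^1$ of the tangential fields $v\min(1,n/|v|)$. \hfill$\Box$

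\section{Higher regularity}

Here we complete the proof of Proposition \ref{eps}. Move the origin to any point of $\Gamma$ over $B_{1/4}$, rotate so that $\nabla h(0)=0$, and put $c=u(0)$. Dilate by a large factor. Let $\phi$ be the harmonic extension to each half-space of $h$, cut off outside $B_2$. Put
\[
\Theta(y)=y+\phi(y)e_3,\qquad Z=(w,\pi,k)=(u\circ\Theta-c,\ p\circ\Theta,\ h).
\]
By \eqref{holder} and the $C^{1,7/8}$ bound on $h$, the norm $\e$ of $(w,\pi,\phi)$ in $W^{1,4}\times L^4\times W^{2,4}$ on the unit half-balls is as small as we please.

The equations become $\mathcal LZ=\mathcal N$. The first component of $\mathcal N$ has the form
\[
v\mapsto\int A_1(\nabla\phi)(\nabla w,\pi):\nabla v+\int_\Pi A_2(\nabla k):\nabla v,
\]
and the other two are $A_3(\nabla\phi)\nabla w$ and $w'\cdot\nabla k$. The coefficients $A_i$ are smooth and vanish at zero, and $A_2$ vanishes to second order.

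Let $m\ge0$. If $m\ge1$, assume inductively that $Z\in X^m$ and $\phi\in H^{m+2}$ near the origin, with norms $O(\e)$. In three dimensions,
\[
L^4\cdot H^1\subset L^2,\qquad W^{1,4}\cdot H^1\subset H^1,
\]
and for $m\ge1$ the space $H^{m+1}$ is an algebra which multiplies $H^m$. We estimate the boundary terms as traces, replacing $k$ by $\phi$. For a cutoff function $\eta$ and a small tangential vector $y$, these product rules give
\[
\|\delta_y(\eta\mathcal N)\|_{Y^m}\le C\e\big(\|\delta_y(\eta Z)\|_{X^m}+\|\delta_y(\eta\phi)\|_{H^{m+2}}+|y|\big).
\]
Since $\phi$ is harmonic, $\|\delta_y(\eta\phi)\|_{H^{m+2}}\le C\|\delta_y(\eta Z)\|_{X^m}+C\e|y|$. Also $[\mathcal L,\eta]Z$ is $O(\e)$ in $Y^{m+1}$. For small $\e$, Proposition \ref{model} therefore yields $\|\delta_y(\eta Z)\|_{X^m}\le C\e|y|$.

Thus the tangential derivatives of $Z$ lie in $X^m$, and $\phi\in H^{m+3}$, on a smaller ball. The transformed Stokes equations, together with the differentiated divergence equation, can be solved for $\partial_3^2w$ and $\partial_3\pi$. So $Z\in X^{m+1}$ there, again with norm $O(\e)$.

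Any given number of steps can be made if the dilation is large enough, which proves smoothness. Two steps bound $k$ in $H^{7/2}\subset C^2$, with constants depending only on $L$, $\mu_\pm$ and $M$. \hfill$\Box$

\section{Derivation of the equations for speed and slope}

In this appendix we prove Proposition \ref{dyn}. If $\theta(r)\le1/4$, then $G_r$ is a John domain with an absolute constant: since $a$ is nondecreasing, one can leave the bubble from any point by increasing $\rho$ and decreasing $z$ at the same rate. In particular $u\in L^6$. Cutting off near the origin, we see that there is no source of mass there, and that $\int T:\nabla(\eta u)=0$ for cutoff functions $\eta$.

Take $r=1$, and write $U,\theta,D$ for their values there. Put $a=0$ for $z\le0$, and
\[
d(z)^2=\int_{a(z)}^1\big(|\nabla u|^2+p^2+|u+Ue_3|^2\big)\rho\,d\rho .
\]
By \eqref{john} and interior estimates, $\int_{-1}^1d^2\,dz\le CD^2$ and $|U'(1)|\le CD$. For $a(z)\le\rho\le1$ we have
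\begin{equation}\label{trace}
|u_\rho|\le Cd(z),\qquad |u_z+U|+\int_\rho^1|T|\,d\rho'\le Cd(z)\log^{1/2}(2/\rho).
\end{equation}
The first bound follows from $|\partial_\rho(u_\rho^2)|\le\rho|\nabla u|^2$, and the second from the Cauchy--Schwarz inequality. Since $a'^2\le a'$ on $(1/2,1)$,
\begin{equation}\label{log}
\int_{1/2}^1(a+a')\,d(z)\log^{1/2}(2/a)\,dz\le CD\big(\theta\log(1/\theta)\big)^{1/2}\le CD\,\theta^{1/3}.
\end{equation}

\medskip\noindent{\bf Proof of (i).} The flux $\psi(z)=\int_{a(z)}^{2\theta}u_z\,\rho\,d\rho$ satisfies $\psi'=-2\theta\,u_\rho(2\theta,z)$. So its oscillation on $(-1,1)$ is at most $C\theta D$. By \eqref{trace},
\[
\psi(z)=-\tfrac12U\big(4\theta^2-a(z)^2\big)+O\big(\theta^{3/2}d(z)\big).
\]
Choose $z_1\in(-1,0)$ and $z_2\in(1-\theta/2,1)$ at which $d\le CD\theta^{-1/2}$. By \eqref{slope}, $a(z_2)\ge\theta/2$. Comparing $\psi(z_1)$ with $\psi(z_2)$, we get $|U|\theta^2\le C\theta D$. \hfill$\Box$

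\medskip\noindent{\bf Proof of (ii).} It suffices to find $\tau,\theta_0,C$ such that $\theta(1)\le\theta_0$ implies $D(\tau)\le\frac12D(1)+C$, and then to iterate. If this fails for a given $\tau\le1/4$, there is a sequence of solutions with $\theta\to0$, $D\to\infty$ and $D(\tau)>D/2$.

Extend $w=(u+Ue_3)/D$, its gradient, and $p/D$ by zero to the bubble. A subsequence converges weakly in $L^2(\mathcal C_1)$, and $w$ converges strongly since it is bounded in $L^6$. The limit $(w_\infty,\pi_\infty)$ has energy at most one and solves the Stokes system off a segment. A segment has zero capacity, so the limit is a solution in $\mathcal C_1$, and $|\nabla w_\infty|+|\pi_\infty|\le C$ in $\mathcal C_{1/2}$.

Let $\eta$ be a cutoff function between $\mathcal C_\tau$ and $\mathcal C_{2\tau}$. Then
\[
\int2\eta\,|e(w)|^2=-\int\frac TD\,w\cdot\nabla\eta-\frac U{D^2}\int_\Gamma\dv_\Gamma(\eta e_3)\,dA.
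\]
The area of $\Gamma\cap\mathcal C_1$ is at most $C\theta$, so the last term tends to zero by (i). The right side therefore tends to $\int2\eta|e(w_\infty)|^2\le C\tau^3$. The means of $\nabla w$ and $p/D$ on $G_\tau$ have limits bounded by $C$. Hence \eqref{john} on $G_\tau$ gives $\limsup D(\tau)/D\le C\tau$, which is a contradiction for small $\tau$. \hfill$\Box$

\medskip\noindent{\bf Proof of (iii).} Let $f\in C_0^\infty(1/2,1)$, and let $\zeta(\rho)$ be a cutoff function supported in $\rho<1$ and equal to $1$ for $\rho\le1/2$. In \eqref{weak} take the field
\[
v=f(z)\,a(z)\,\zeta(\rho)\,\rho^{-1}e_\rho,
\]
extended to the bubble as a Lipschitz field. The radial and azimuthal stresses differ by $2\rho\,\partial_\rho(u_\rho/\rho)$. Hence
\begin{align*}
\int_a^1T:\nabla v\,\rho\,d\rho
&=\int_a^1\Big(-2fa\zeta\,\partial_\rho\frac{u_\rho}\rho+fa\zeta'T_{\rho\rho}+(fa)'\zeta\,T_{\rho z}\Big)d\rho\\
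&=2f\,u_\rho(a,z)+O\big((a+a')\,d(z)\log^{1/2}(2/a)\big).
\end{align*}
The surface term divided by $2\pi$ is the variation of $\int a(1+a'^2)^{1/2}dz$ in the direction $f$, which is $\int f\,dz+O(\theta)$. On $\Gamma$ we have $u_\rho=a'u_z$. So \eqref{trace} and \eqref{log} give
\begin{equation}\label{local}
\Big|\int f\,(1-2Ua')\,dz\Big|\le C_f(1+D)\,\theta^{1/3}.
\end{equation}

Now consider any sequence of solutions with $\theta(2)\to0$ and $D(2)\le M$. For each fixed $s\in(0,2]$ we have $\theta(s)\to0$. By (ii) and (i), eventually $D(s)\le C_M$, the difference $U(s)-U(1)$ is bounded, and
\[
\limsup|U(1)|\,a(s)\le C_Ms.
\]
By \eqref{local} at the scales $s$ and a partition of unity, $2U(1)a'\to1$ as distributions on $(0,2)$. The monotone functions $2U(1)a(z)$ therefore converge pointwise to $z$. Taking $z=1$ proves (iii). \hfill$\Box$

\medskip\noindent{\bf Proof of (iv).} We apply Lorentz's reciprocal identity with the Stokeslet $P$, whose strain and stress are given by
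\[
P=\frac1{8\pi}\Big(\frac{e_3}{|x|}+\frac{zx}{|x|^3}\Big),\qquad
e(P)=\frac z{8\pi|x|^3}\Big(I-\frac{3\,x\otimes x}{|x|^2}\Big),\qquad
\Sigma=-\frac{3z\,x\otimes x}{4\pi|x|^5}.
\]
Let $\eta$ be a cutoff function between $\mathcal C_{1/2}$ and $\mathcal C_1$, let $\eta_r=\eta(\cdot/r)$, and put
\[
\mathcal I(r)=\int_{G_r}(TP-\Sigma u)\cdot\nabla\eta_r\,dx .
\]
We have $\int_{\RR^3}\Sigma e_3\cdot\nabla\eta_r=1$, and the bubble contributes $O(\theta(r)^2)$ to this integral. So (i) gives $\mathcal I(r)=U(r)+O(D(r))$.

Let $\chi=\eta_{r_2}-\eta_{r_1}$, and take $v=\chi P$ in \eqref{weak}. Since $T:\nabla P=\Sigma:\nabla u$ in the fluid, integration by parts yields
\begin{equation}\label{recip}
\mathcal I(r_2)-\mathcal I(r_1)=-\int_\Gamma\chi\,\big(\dv_\Gamma P+\Sigma u\cdot\nu\big)\,dA-\int_\Gamma P\cdot\nabla_\Gamma\chi\,dA,
\end{equation}
where $\nu$ points into the bubble. The last integral is $O(1)$.

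We now regard $\theta$ and $U$ as functions of $z$ along $\Gamma$. Put $\omega=\theta+a'$, so that $\omega\le2$, $|z\theta'|\le\omega$ and $|x\cdot\nu|\le\omega|x|$. We have $\dv_\Gamma P=-\nu\cdot e(P)\nu$, $x\cdot u=z(1+\theta a')u_z$, and $x\cdot\nu\,dA=2\pi z^3\theta\theta'\,dz$. Thus
\[
-\dv_\Gamma P\,dA=\frac\theta4\big(1+O(\omega^2)\big)\frac{dz}z,\qquad
-\Sigma u\cdot\nu\,dA=\frac32\,u_z\big(1+O(\theta\omega)\big)\,\theta\theta'\,dz .
\]
On an interval $(r/2,r)$ with $r_1\le r\le r_2$, we have $\theta\le2\theta(r)$, $|U|\theta+z|U'|\le C_M$, and
\[
\int\omega\,\frac{dz}z\le C\theta(r),\qquad\int|u_z+U|\,\omega\,\frac{dz}z\le C_M\theta(r)^{1/3},
\]
the last by \eqref{trace} and \eqref{log}. So dropping the $O$-terms and replacing $u_z$ by $-U$ costs at most $C_M\theta(r)^{4/3}$ on this interval. Since $\theta(r)\le2\theta(s)$ for $r\le s\le2r$, the sum of these errors over a dyadic covering is bounded by the right side of (iv).

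What remains of \eqref{recip} is
\[
\frac14\int\chi\theta\,\frac{dz}z-\frac32\int\chi U\theta\theta'\,dz
=\frac14\int_{r_1}^{r_2}\theta\,\frac{dz}z+O(1)+\frac34\int(\chi U)'\,\theta^2\,dz .
\]
By (i), the last term is at most $C_M+C_M\int_{r_1}^{r_2}\theta^2\,dz/z$ in absolute value. This proves (iv). \hfill$\Box$

\end{document}
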